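\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\osc}{osc}

\title{The finite-temperature Airy line ensemble: uniqueness and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finite-temperature Airy line ensemble is the edge limit of trapped free fermions and of the periodic Schur process. We show that it is universal beyond free fermions. First, we prove that it is the only line ensemble on a circle with the area-tilted Brownian Gibbs property, up to an independent vertical shift. No growth or symmetry assumption is needed. Second, we prove that a gas of ordered loops with short-range repulsion converges to it as soon as the weight of a single loop has the appropriate Brownian limit. The gas need not be integrable, convex or monotone. Finally, we apply this criterion to interacting lattice fermions in a general trap, to cylindric crystals with general step weights, and to the $q$-Whittaker deformation of the cylindric Plancherel process.
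\end{abstract}

\section{Introduction}\label{sec:intro}

At the edge of a one-dimensional gas of free fermions, there is a range of temperatures in which thermal and quantum fluctuations are comparable. The scaling limit in this range depends on a parameter $\alpha>0$, which we fix throughout. It is the determinantal process on $[0,\alpha)\times\R$ with kernel
\begin{equation}\label{eq:kernel}
M_\alpha(t,x;t',y):=
\begin{cases}
\displaystyle\int_\R \frac{e^{(t-t')v}}{1+e^{-\alpha v}}\Ai(x+v)\Ai(y+v)\,dv & \text{if } t\le t',\\[3mm]
\displaystyle-\int_\R \frac{e^{(t-t')v}}{1+e^{\alpha v}}\Ai(x+v)\Ai(y+v)\,dv & \text{if } t>t'.
\end{cases}
\end{equation}
We denote its points at time $t$ by $\A_1(t)>\A_2(t)>\cdots$ and call $\A$ the \emph{finite-temperature Airy line ensemble}. The distribution function of $\A_1(0)$ is
\[
F_\alpha(s):=\det\bigl(I-M_\alpha(0,\cdot\,;0,\cdot)\bigr)_{L^2(s,\infty)} .
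\]
It was found by Johansson~\cite{Joh} and links the Gumbel law to the Tracy--Widom law. See \cite{DLMS,LMS,LW} for trapped fermions and for the multi-time kernel. Betea and Bouttier~\cite{BB} obtained \eqref{eq:kernel} from Borodin's periodic Schur process~\cite{Bor}, and predicted that $F_\alpha$ is universal. Recently Dimitrov, Sarieddine, Yang and Zhou~\cite{DSYZ} constructed $\A$ as a line ensemble, under the name of periodic Airy line ensemble, and pointed to its Gibbs property as further evidence of universality. To our knowledge, all the models previously shown to converge to $\A$ are free fermion models. The purpose of this paper is to remove this restriction.

Let $\T:=\R/\alpha\Z$, and let all Brownian motions have variance $2$ per unit time. A \emph{Gibbs ensemble} is a random infinite sequence $\bL=(L_1>L_2>\cdots)$ of continuous functions on $\T$ with the following property. For every $k$ and every closed arc $I$ of length less than $\alpha$, the conditional law of $L_1,\dots,L_k$ on $I$, given everything else, is that of independent Brownian bridges, reweighted by $\exp(-\sum_{j\le k}\int_I L_j)$ and conditioned to remain ordered and above $L_{k+1}$. Equivalently, the curves $L_j(t)-t^2$ have the Brownian Gibbs property of Corwin and Hammond~\cite{CH} on intervals shorter than one period.

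\begin{thm}\label{thm:class}
An ensemble $\bL$ is a Gibbs ensemble if and only if it has the law of $(\A_j+\zeta)_{j\ge1}$ for some real random variable $\zeta$ independent of $\A$.
\end{thm}

This is the finite-temperature counterpart of the characterization of the Airy line ensemble by Aggarwal and Huang~\cite{AH}. Their theorem concerns the real line and does not apply here. It requires the top curve to be close to a parabola, which in applications such as \cite{ACH,Liao} is checked through exact formulas. Theorem~\ref{thm:class} has no such hypothesis, and this leads to a universality criterion with no integrable input.

To state it, call \emph{loop} an element of the Skorokhod space on $[0,\alpha]$, and \emph{stack} a finite or infinite sequence of loops $\bL=(L_1>L_2>\cdots)$. Inequalities are pointwise, and missing loops are set to $-\infty$. Let $\mu_N$ be a measure on loops, and let $w_N(L\mid\bL)$ be a weight for placing $L$ on top of $\bL$, such that
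\begin{equation}\label{eq:repulsive}
0\le w_N(L\mid \bL)\le \one_{L>L_1}.
\end{equation}
A \emph{loop gas} with \emph{activity} $\mu_N$ and \emph{interaction} $w_N$ is a random stack such that, for all measurable $\psi\ge0$,
\begin{equation}\label{eq:balanceN}
\E\bigl[\psi(L_1;L_2,L_3,\dots)\one_{\bL\neq\emptyset}\bigr]
=\E\int\psi(L;\bL)\,w_N(L\mid\bL)\,\mu_N(dL).
\end{equation}
This is a one-sided form of the Georgii--Nguyen--Zessin equation~\cite{NZ}. It holds in particular for the grand canonical ensemble in which a finite stack has weight $\prod_j w_N(L_j\mid L_{j+1},\dots)\mu_N(dL_j)$. The limiting activity is
\[
\mu(dL):=e^{-\int_\T L}\,\Lambda(dL),\qquad
\Lambda:=\frac1{\sqrt{4\pi\alpha}}\int_\R P^{x\to x}\,dx,
\]
where $P^{x\to x}$ is the law of the Brownian bridge of duration $\alpha$ from $x$ to $x$.

\begin{thm}\label{thm:univ}
Consider a sequence of loop gases. Assume that, for all $a\in\R$ and $\eps>0$, as $N\to\infty$:
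\begin{itemize}
\item[(i)] the restriction of $\mu_N$ to $\{\sup L>a\}$ converges weakly, as a finite measure, to that of $\mu$;
\item[(ii)] $\int \one_{\sup L>a}\,\one_{L>L_1+\eps}\,\bigl(1-w_N(L\mid\bL)\bigr)\,\mu_N(dL)$ tends to $0$ in probability.
\end{itemize}
Then $(L_1,\dots,L_k)$ converges in law to $(\A_1,\dots,\A_k)$ for every $k$. In particular $\Prob(L_1(0)\le s)\to F_\alpha(s)$.
\end{thm}

Condition (i) is an invariance principle for one loop, and (ii) says that the repulsion has vanishing range. Nothing is assumed about the bulk of the gas. We illustrate the criterion on three families of models.

\paragraph{(a) Interacting fermions in a trap.}
Let $V:\R\to\R$ be continuous with $\liminf_{|x|\to\infty}V(x)/|x|>0$. Assume that $V$ has a largest zero $x_0$, where it has a positive derivative. Let $U(d)\ge0$, $d\ge1$, be any sequence with $U(d)=o(d^{-3})$. Consider spinless fermions on $\Z$, with occupation numbers $n_x=c_x^\dagger c_x$ and Hamiltonian
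\[
H=\sum_x\bigl(2n_x-c_x^\dagger c_{x+1}-c_{x+1}^\dagger c_x\bigr)+\sum_xV(x/N)\,n_x+\sum_{x<y}U(y-x)\,n_xn_y .
\]
Set $\ell:=(N/V'(x_0))^{1/3}$. Let $X_1>X_2>\cdots$ be the particle positions in the grand canonical state proportional to $e^{-\alpha\ell^2H}$.

\paragraph{(b) Cylindric crystals.}
Let $p$ be a probability distribution on $\Z$ with mean $0$, variance $\sigma^2$ and exponential tails. Assume that its support generates $\Z$ and that it is maximal at $0$. Set $\ell:=\sigma\sqrt{N/(2\alpha)}$ and $u:=e^{-\alpha/(N\ell)}$. Consider periodic sequences of integer partitions $(\lambda(i))_{i\in\Z/N\Z}$ with
\[
\Prob(\lambda)\ \propto\prod_{i\in\Z/N\Z}\Biggl(u^{|\lambda(i)|}\prod_{j\ge1}\frac{p\bigl(\lambda_j(i+1)-\lambda_j(i)\bigr)}{p(0)}\Biggr).
\]

\paragraph{(c) The $q$-deformed cylindric Plancherel process.}
Fix $q\in[0,1)$. For $\vartheta>0$ set $\ell:=\vartheta^{1/3}$ and $\beta:=\alpha/\ell$. Consider $\beta$-periodic partition-valued paths $\lambda(\cdot)$ which gain or lose one box at a time. With respect to Lebesgue measure on the jump times, give a path the weight $\exp(-\int_0^\beta|\lambda|)$, times $\vartheta$ for each jump, times $1-q^d$ each time a difference $\lambda_j-\lambda_{j+1}$ drops from $d$ to $d-1$. For $q=0$ this is the cylindric Plancherel process of~\cite{BB}. For $q>0$ it is a continuous-time instance of the periodic $q$-Whittaker process~\cite{Kos,HW}.

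\begin{thm}\label{thm:models}
As $N\to\infty$ or $\vartheta\to\infty$, we have in the models (a), (b) and (c) respectively
\[
\frac{X_j-Nx_0}{\ell}\to\A_j(0),\qquad
\frac{\lambda_j(\lfloor Nt/\alpha\rfloor)-\ln p(0)/\ln u}{\ell}\to\A_j(t),\qquad
\frac{\lambda_j(t/\ell)-2\vartheta}{\ell}\to\A_j(t).
\]
The convergence holds in law, jointly for finitely many $j$, and as processes in $t$ in the last two cases.
\end{thm}

The function $F_\alpha$ also occurs in the solution of the KPZ equation, a coincidence discussed in~\cite{DLMS,BB}. Let $\mathcal Z$ solve $\partial_T\mathcal Z=\frac12\partial_x^2\mathcal Z+\dot W\mathcal Z$, with $\dot W$ a space-time white noise and with delta initial data. Then \cite{ACQ,BG}
\begin{equation}\label{eq:acq}
\E\exp\bigl(-e^{-\alpha s+\alpha^3/12}\mathcal Z(2\alpha^3,0)\bigr)=F_\alpha(s).
\end{equation}
The Gibbs property gives this identity a geometric meaning: the KPZ height is what remains of $\A_1$ when the loops are lowered until each touches the next.

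\begin{cor}\label{cor:kpz}
The limit
\[
\lim_{k\to\infty}\Bigl(\alpha\A_1(0)-\alpha\sum_{j=1}^k\min_\T(\A_j-\A_{j+1})+\ln k\Bigr)
\]
exists almost surely and has the law of $\ln\mathcal Z(2\alpha^3,0)+\alpha^3/12$.
\end{cor}

This is a continuum analogue of the independent shift in the correspondence of Imamura, Mucciconi and Sasamoto~\cite{IMS}.

Let us describe the proofs. Interactions should be irrelevant at an edge because particles are dilute there, see e.g.~\cite{Ste}. The difficulty is that the dense region below might still transmit information to the top. We show that it transmits only its height, because deep loops are almost flat whatever lies beneath them. Indeed, the pressure under the $k$-th loop is governed by the local density, so it is almost uniform around the circle. By force balance, the average of the top $k$ loops is then almost flat. An energy inequality transfers this to the individual loops.

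Once a deep loop is flat, we compare it with constant floors by monotonicity, in the spirit of \cite{CH,AH}. Convexity as a route to uniqueness is familiar from the work of Funaki and Spohn~\cite{FuS} on gradient models. The zero-temperature version of our reference model, with a constant floor, was studied in~\cite{FeS,DS}.

\paragraph{Outline.}
Section~\ref{sec:warm} introduces Brownian loops above a floor. Section~\ref{sec:flat} contains the main estimate, the flatness of deep loops. In Section~\ref{sec:limits} we study limits of loop gases, and in Section~\ref{sec:unique} we prove Theorems~\ref{thm:class} and~\ref{thm:univ} and Corollary~\ref{cor:kpz}. The three models are treated in Section~\ref{sec:models}, and Section~\ref{sec:concl} lists some open questions. Appendix~\ref{sec:walks} contains the facts we need on closed random walks.

\section{Warm-up: Brownian loops above a floor}\label{sec:warm}

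Until the end of Section~\ref{sec:unique}, $c$ and $C$ denote positive constants that depend only on $\alpha$. Integrals of functions of time are over $\T$, and $\|\cdot\|$ is the uniform norm.

For $L\in C(\T)$ we define its \emph{height} $h(L):=\alpha^{-1}\int L$ and its \emph{shape} $\eta(L):=L-h(L)$. We abbreviate $h_j:=h(L_j)$ and $\eta_j:=\eta(L_j)$. In these coordinates
\[
\mu=(4\pi\alpha)^{-1/2}e^{-\alpha h}\,dh\,\nu(d\eta),
\]
where $\nu$ is a centered Gaussian measure, invariant under the rotations of $\T$. In particular $\mu(\max L>a)<\infty$. For $g\in C^2(\T)$, the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\int\psi(L)\,\mu(dL)=\int\psi(L+g)\exp\Bigl(-\int g+\frac12\int g''L-\frac14\|g'\|_2^2\Bigr)\mu(dL).
\end{equation}

Given a \emph{floor} $f\in C(\T)$, set
\[
Z_n(f):=\mu^{\otimes n}(L_1>\cdots>L_n>f)\in(0,\infty).
\]
Let $P_n^f$ be the normalized restriction of $\mu^{\otimes n}$ to this set, with expectation $\E_n^f$ and with the convention $L_{n+1}=f$. Adding a constant $b$ to $f$ translates all loops by $b$ and multiplies $Z_n$ by $e^{-n\alpha b}$.

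The Dirichlet eigenvalues of $-\partial_x^2+x$ on $(0,\infty)$ are $a_1<a_2<\cdots$, where the $-a_i$ are the zeros of $\Ai$. By the Karlin--McGregor formula and the bound $a_i\le Ci^{2/3}$,
\begin{equation}\label{eq:Zflat}
Z_n(0)=\sum_{i_1<\cdots<i_n}e^{-\alpha(a_{i_1}+\cdots+a_{i_n})}\ge e^{-Cn^{5/3}}.
\end{equation}

\begin{lem}\label{lem:gaps}
Under $P_n^f$, the variables $d_j:=\min(L_j-L_{j+1})$, $1\le j\le n$, are independent and exponential with rates $j\alpha$. They are independent of the shapes, whose law is proportional to
\begin{equation}\label{eq:shapes}
\exp\Bigl(-\alpha\sum_{j=1}^nj\max(\eta_{j+1}-\eta_j)\Bigr)\prod_{j=1}^n\nu(d\eta_j).
\end{equation}
\end{lem}

\begin{proof}
We have $h_j-h_{j+1}=d_j+\max(\eta_{j+1}-\eta_j)$ and $\sum_jh_j=nh(f)+\sum_jj(h_j-h_{j+1})$. For fixed shapes, the change of variables from $(h_j)$ to $(d_j)$ has Jacobian one, and the ordering becomes $d_j>0$.
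\end{proof}

The exponential factor in \eqref{eq:shapes} is at most $1$ and is continuous in the shapes and in $f$. So the shapes have Gaussian tails, locally uniformly in $f$. This justifies the differentiations under expectations made below.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(a)] The measure $\mu^{\otimes n}$ is log-concave.
\item[(b)] For $J\subset\{1,\dots,n\}$ we have $\E_n^f\bigl\|\sum_{j\in J}(\eta_j-\E_n^f\eta_j)\bigr\|\le C|J|^{1/2}$.
\item[(c)] If $f\le\tilde f$, then $P_n^f$ is stochastically dominated by $P_n^{\tilde f}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) It is the product of a Gaussian measure and of a measure with log-linear density~\cite{Pre,Borell}.

(b) Harg\'e's inequality~\cite{Har} states the following. If $X$ has a log-concave density with respect to the law of a centered Gaussian vector $Y$, then $\E\phi(X-\E X)\le\E\phi(Y)$ for every convex $\phi$. The density in \eqref{eq:shapes} is log-concave, bounded and continuous, so the inequality applies to it by piecewise linear approximation. Under $\nu^{\otimes n}$, the sum $\sum_{j\in J}\eta_j$ has the law of $|J|^{1/2}\eta_1$.

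(c) First impose the ordering only on a dyadic grid of times. The values on the grid then have a density made of Gaussian factors in the increments, exponentials of linear terms, and the indicator of the ordering. The densities $\rho,\tilde\rho$ for the two floors satisfy $\rho(x\wedge y)\tilde\rho(x\vee y)\ge\rho(x)\tilde\rho(y)$, which implies stochastic domination~\cite{KR}. As the grid is refined, the measures converge to $P_n^f$ and $P_n^{\tilde f}$ by dominated convergence.
\end{proof}

Call \emph{test function} a bounded Lipschitz function of finitely many values $L_j(t)$. Set
\[
R_k(f):=\frac{Z_{k+1}(f)}{Z_k(f)},\qquad \gamma_k:=\frac1\alpha\ln R_k(0).
\]

\begin{lem}\label{lem:sandwich}
For every test function $\phi$ there is a constant $C_\phi$ such that, for all $f$ and all $k$ at least equal to the largest index involved in $\phi$,
\begin{equation}\label{eq:sandwich}
\bigl|\E_k^f\phi(\bL-h(f)+\gamma_k)-\E_k^0\phi(\bL+\gamma_k)\bigr|\le C_\phi\|\eta(f)\|.
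\end{equation}
Moreover
\begin{equation}\label{eq:Rk}
\bigl|\alpha^{-1}\ln R_k(f)+h(f)-\gamma_k\bigr|\le\|\eta(f)\|.
\end{equation}
\end{lem}

\begin{proof}
By translation we may assume $h(f)=0$. Let $\delta=\|f\|$. Then $P_k^f$ lies stochastically between the translates of $P_k^0$ by $-\delta$ and by $\delta$. In a monotone coupling with the second translate, each value $L_j(t)$ therefore differs from its counterpart by at most $2\delta$ in mean. This gives \eqref{eq:sandwich}. Next, $R_k(f)=\E_k^fZ_1(L_1)$ is nonincreasing in $f$. It thus lies between $e^{-\alpha\delta}R_k(0)$ and $e^{\alpha\delta}R_k(0)$.
\end{proof}

\begin{lem}\label{lem:global}
An infinite stack of continuous functions on $\T$ is a Gibbs ensemble if and only if, for every $k$, the law of $(L_1,\dots,L_k)$ given $(L_{k+1},L_{k+2},\dots)$ is $P_k^{L_{k+1}}$.
\end{lem}

\begin{proof}
The Markov property of Brownian bridges shows that $P_k^f$ has the required conditional laws on arcs. This proves one implication.

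Conversely, condition a Gibbs ensemble on its loops of index larger than $k$, with $L_{k+1}=f$. The law of the top $k$ loops is invariant under resampling on $[-\alpha/3,\alpha/3]$ followed by resampling on $[\alpha/6,5\alpha/6]$. The outcome of this operation depends only on the initial values at the times $\pm\alpha/3$. On these values it acts as a Markov kernel with a positive density on the set of configurations that are strictly ordered above $f$. Such a kernel has at most one invariant law. Hence the conditional law is $P_k^f$.
\end{proof}

\section{Flatness of the deep loops}\label{sec:flat}

This section is devoted to the following estimate, which is uniform in the floor.

\begin{prop}\label{prop:flat}
For every large integer $K$ and every $f\in C(\T)$, we have under $P_{12K}^f$
\[
\frac1K\sum_{j=2K}^{4K}\E\|\eta_j\|\le CK^{-1/36},\qquad \E(h_K-h_{11K})\le CK^{2/3}.
\]
\end{prop}

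We fix $f$ and $n=12K$. Unless otherwise indicated, $\E$ stands for $\E_n^f$ in this section. We set
\[
u_j:=\E\eta_j,\qquad S_k:=u_1+\cdots+u_k .
\]

\paragraph{The pressure.}
We begin with the force that the top $k$ loops exert on their floor.

\begin{lem}\label{lem:pressure}
Let $b\in C(\T)$ and $v_j:=\E_k^b\eta_j$. The distribution $p_k^b:=k-\frac12(v_1+\cdots+v_k)''$ is a positive measure on $\T$ of mass $k\alpha$, and
\begin{equation}\label{eq:energy}
\frac14\sum_{j=1}^k\|v_j'\|_2^2\le\int\eta(b)\,dp_k^b .
\end{equation}
\end{lem}

\begin{proof}
The function $\Phi:=-\ln Z_k$ is nondecreasing on $C(\T)$, hence $k\alpha$-Lipschitz by its behavior under translation. It is convex by Lemma~\ref{lem:basic}(a). For $g\in C^2(\T)$, apply \eqref{eq:CM} with $\eps g$ to each of the $k$ loops. This gives
\[
\frac{d}{d\eps}\Phi(b+\eps g)\Big|_{\eps=0}=k\int g-\frac12\int g''\,(v_1+\cdots+v_k).
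\]
The derivative is nonnegative for $g\ge0$, so $p_k^b$ is a positive measure. Its mass is found by taking $g=1$. By the Lipschitz property, the derivative equals $\int g\,dp_k^b$ for all continuous $g$.

To prove \eqref{eq:energy} we may assume $h(b)=0$. Rotation invariance gives $\E_k^0\eta_j=0$. So the derivative of $\Phi$ at $0$ in the direction $b$ vanishes, and $\Phi(b)\ge\Phi(0)$ by convexity. For $g_1,\dots,g_k\in C^2(\T)$ of mean zero, consider
\[
\Psi(\eps):=-\ln\mu^{\otimes k}\bigl(L_1+\eps g_1>\cdots>L_k+\eps g_k>(1-\eps)b\bigr).
\]
It is convex by Lemma~\ref{lem:basic}(a). By \eqref{eq:CM},
\[
\Psi(\eps)=\Phi((1-\eps)b)-\ln\E_k^{(1-\eps)b}\exp\Bigl(-\frac\eps2\sum_j\int g_j''\eta_j\Bigr)+\frac{\eps^2}4\sum_j\|g_j'\|_2^2 .
\]
Thus $\Psi(0)=\Phi(b)\ge\Phi(0)$, while $\Psi(1)\le\Phi(0)+\frac14\sum_j\|g_j'\|_2^2$ by Jensen's inequality. The bound $\Psi'(0)\le\Psi(1)-\Psi(0)$ now yields
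\[
-\int b\,dp_k^b+\frac12\sum_j\int g_j''v_j\le\frac14\sum_j\|g_j'\|_2^2 .
\]
Optimizing over the $g_j$ gives \eqref{eq:energy}.
\end{proof}

Under $P_n^f$, the top $k$ loops have law $P_k^{L_{k+1}}$ given the others. Hence $k-\frac12S_k''=\E p_k^{L_{k+1}}$ is a positive measure of mass $k\alpha$. It follows that, for all $k\le n$,
\begin{equation}\label{eq:apriori}
\|S_k''\|_{\mathrm{TV}}+\|S_k'\|+\|S_k\|\le Ck .
\end{equation}
In particular every $u_j$ is Lipschitz.

\paragraph{The thickness of the stack.}
We now prove the second bound of Proposition~\ref{prop:flat}. Translate so that $\max f=0$. Under $P_n^0$ all heights are positive. Dropping the ordering and using \eqref{eq:Zflat}, we get
\[
\E_n^0\exp\Bigl(\frac\alpha2\sum_jh_j\Bigr)\le \frac{C^n}{Z_n(0)}\le e^{Cn^{5/3}} .
\]
Jensen's inequality and Lemma~\ref{lem:basic}(c) then give $\sum_{j\le i}\E h_j\le Cn^{5/3}$ for every $i\le n$. Taking $i=K$ shows that $\E h_K\le CK^{2/3}$.

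At a time where $f$ vanishes, all loops are positive. So $\sum_{j\le n}\E h_j\ge-\|S_n\|\ge-Cn$. Subtracting the previous bound for $i=11K$, we get $K\,\E h_{11K}\ge\sum_{j>11K}\E h_j\ge-CK^{5/3}$. Altogether,
\begin{equation}\label{eq:thick}
\E(h_K-h_{11K})\le CK^{2/3}.
\end{equation}

\paragraph{From the center of mass to individual loops.}
The next lemma controls the shapes by a single partial sum $S_{k_*}$.

\begin{lem}\label{lem:individual}
For $4K\le k_*\le10K$ we have
\[
\sum_{j=2K}^{k_*-2K}\E\|\eta_j\|\le C\bigl(\|S_{k_*}'\|_2+K^{17/18}\bigr).
\]
\end{lem}

\begin{proof}
Let $r:=\lfloor K^{2/9}\rfloor$ and $B_k:=(\eta_{k-r+1}+\cdots+\eta_k)/r$. By Lemma~\ref{lem:basic}(b), $\E\|B_k-\E B_k\|\le Cr^{-1/2}$. The ordering of the loops gives
\[
\eta_{k+1}\le \E B_k+\|B_k-\E B_k\|+h_{k-r+1}-h_{k+1}.
\]
Integrate this against the positive measure $p_k^{L_{k+1}}$ and take expectations. By \eqref{eq:energy} and Jensen's inequality,
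\[
\frac14\sum_{j\le k}\|u_j'\|_2^2\le\frac1{2r}\int S_k'\,(S_k'-S_{k-r}')+CK\bigl(r^{-1/2}+\E(h_{k-r+1}-h_{k+1})\bigr).
\]
We have
\[
2\int S_k'(S_k'-S_{k-r}')=\|S_k'\|_2^2-\|S_{k-r}'\|_2^2+\|S_k'-S_{k-r}'\|_2^2 .
\]
The last term is at most $r\sum_{k-r<j\le k}\|u_j'\|_2^2$, so it is absorbed by the left-hand side. We are left with
\[
\sum_{j\le k-r}\|u_j'\|_2^2\le\frac{\|S_k'\|_2^2-\|S_{k-r}'\|_2^2}{r}+CK\bigl(r^{-1/2}+\E(h_{k-r+1}-h_{k+1})\bigr).
\]
Average this over $k=k_*-ir$, $0\le i<\lfloor K/r\rfloor$. Both differences telescope, and \eqref{eq:thick} gives
\begin{equation}\label{eq:means}
\sum_{j\le k_*-K}\|u_j'\|_2^2\le\frac2K\|S_{k_*}'\|_2^2+C\bigl(Kr^{-1/2}+rK^{2/3}\bigr)\le\frac2K\|S_{k_*}'\|_2^2+CK^{8/9}.
\end{equation}

Finally, $L_j$ lies between the average of $L_{j-r+1},\dots,L_j$ and that of $L_j,\dots,L_{j+r-1}$. Hence
\[
\|\eta_j\|\le\|B_j\|+\|B_{j+r-1}\|+h_{j-r}-h_{j+r}.
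\]
Take expectations, sum over $j$, and use \eqref{eq:thick} and $\|u_i\|\le C\|u_i'\|_2$. The sum in the lemma is then at most $C\sum_{i\le k_*-K}\|u_i'\|_2+CK^{8/9}$. We conclude by \eqref{eq:means} and the Cauchy--Schwarz inequality.
\end{proof}

With $k_*=10K$ and \eqref{eq:apriori}, we obtain a first bound:
\begin{equation}\label{eq:first}
\sum_{j=2K}^{8K}\E\|\eta_j\|\le CK .
\end{equation}
To improve it, we must show that the pressure is almost uniform. We will read the pressure off the free energy of a thin band of loops.

\paragraph{Loops in a channel.}
For an integer $m\ge1$ and $a,b\in C(\T)$, let
\[
G(a,b):=-\ln\mu^{\otimes m}(a>L_1>\cdots>L_m>b),\qquad \kappa_m:=\pi^2\sum_{j=1}^mj^2 .
\]
The function $G$ is convex and nonincreasing in $a$, and nondecreasing in $b$. It increases by $m\alpha x$ when both walls are raised by a constant $x$.

\begin{lem}\label{lem:channel}
If $a\in C^2(\T)$ satisfies $1\le a\le A$ and $|a''|\le a$, then
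$\bigl|G(a,0)-\kappa_m\int a^{-2}\bigr|\le CmA^2$.
\end{lem}

\begin{proof}
We use a classical change of variables for the heat equation. Let $\tau(t):=\int_0^ta^{-2}$. If $v(\tau,y)$ solves $v_\tau=v_{yy}$ on $(0,1)$, then differentiation shows that
\[
z(t,x):=a^{-1/2}e^{-a'x^2/(4a)}\,v\bigl(\tau(t),x/a\bigr)
\qquad\text{solves}\qquad z_t=z_{xx}-\frac{a''}{4a}\,x^2z
\]
on $0<x<a(t)$. Dirichlet conditions are preserved. As $a$ is periodic, the propagator of this equation over one period is conjugate to the Dirichlet heat semigroup of $(0,1)$ at time $\tau(\alpha)$. Its eigenvalues are $Q^{j^2}$, $j\ge1$, with $Q:=e^{-\pi^2\tau(\alpha)}$.

Replace the potential $x$ by $a''x^2/(4a)$ in the definition of $\mu$. This changes $G(a,0)$ by at most $CmA^2$. By the Feynman--Kac and Karlin--McGregor formulas, the new partition function is $\sum_{j_1<\cdots<j_m}Q^{j_1^2+\cdots+j_m^2}$. It lies between $e^{-\kappa_m\tau(\alpha)}$ and $e^{-\kappa_m\tau(\alpha)}(1-Q)^{-m}$. Since $\tau(\alpha)\ge\alpha/A^2$, we have $-\ln(1-Q)\le CA^2$.
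\end{proof}

\begin{lem}\label{lem:uniform}
There exists $k\in[6K,7K]$ such that $\|S_k'\|_2\le CK^{35/36}$.
\end{lem}

\begin{proof}
Set $m:=\lfloor K^{5/9}\rfloor$ and $W:=K^{2/9}$, so that $mW^2\le K$ and $cKW^3\le\kappa_m\le CKW^3$. By \eqref{eq:thick}, \eqref{eq:first} and averaging, we can choose $k\in[6K,7K]$ such that
\[
\E\|\eta_k\|+\E\|\eta_{k+m+1}\|\le C,\qquad \E D\le CW,\qquad\text{where } D:=h_k-h_{k+m+1}.
\]
Let $\Sigma:=\eta_1+\cdots+\eta_k$. By Markov's inequality and Lemma~\ref{lem:basic}(b), there is a constant $\rho\ge1$ such that the event
\[
\mathcal E:=\bigl\{\|\eta_k\|\le\rho,\ \|\eta_{k+m+1}\|\le\rho,\ D\le\rho W,\ \|\Sigma-S_k\|\le\rho K^{1/2}\bigr\}
\]
has probability at least $3/4$.

For $g\in C^2(\T)$, put $\Delta(g):=G(L_k+g,L_{k+m+1})-G(L_k,L_{k+m+1})$. Integrating out $L_{k+1},\dots,L_{k+m}$ leaves the factor $e^{-G(L_k,L_{k+m+1})}$ in the density of the other loops. Apply \eqref{eq:CM} to each of the top $k$ loops, and keep only the configurations for which this factor is nonzero. We get
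\begin{equation}\label{eq:shift}
\E\exp\Bigl(-\Delta(g)-k\int g+\frac12\int g''\Sigma-\frac k4\|g'\|_2^2\Bigr)\le1 .
\end{equation}
On $\mathcal E$, each of $L_k$ and $L_{k+m+1}$ is within $\rho$ of its height. The monotonicity of $G$ and Lemma~\ref{lem:channel} therefore give
\begin{equation}\label{eq:Delta}
\Delta(g)\le\kappa_m\int\Bigl(\frac1{(D-2\rho+g)^2}-\frac1{(D+2\rho)^2}\Bigr)+CK,
\end{equation}
provided that $g\le W$ and $D-2\rho+g\ge\max(1,|g''|)$.

We first check that the band is not too thin. Let $\delta\in(0,1/2)$ and take $g=2\delta W$. On $\mathcal E\cap\{D\le\delta W\}$, for large $K$, the exponent in \eqref{eq:shift} is at least
\[
cKW\delta^{-2}-CK-CKW\delta .
\]
We fix $\delta$ so small that this exceeds $KW$. Then this event has probability at most $e^{-KW}$. Consequently $\mathcal E':=\mathcal E\cap\{D>\delta W\}$ has probability at least $1/2$.

Now let $\xi\in C^2(\T)$ have mean zero and $\|\xi''\|\le1$. On $\mathcal E'$, expand \eqref{eq:Delta} to second order with $g=W^{1/2}\xi$. The term linear in $g$ integrates to zero, so the integral is at most $CW^{-3}$. Hence $\Delta(W^{1/2}\xi)\le CK$. As $\Delta$ is convex and vanishes at $0$,
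\[
\Delta(K^{-1/2}\xi)\le CK^{1/2}W^{-1/2}\quad\text{on }\mathcal E'.
\]
Use \eqref{eq:shift} with $g=K^{-1/2}\xi$, restricted to $\mathcal E'$. It gives
\[
\frac{1}{2K^{1/2}}\int\xi''S_k\le CK^{1/2}W^{-1/2}+C,\qquad\text{hence}\qquad\int\xi''S_k\le CK^{8/9}.
\]
Since $S_k$ has mean zero and $\xi$ is arbitrary, $\|S_k\|_1\le CK^{8/9}$. With \eqref{eq:apriori} we deduce
\[
\|S_k\|^2\le 2\|S_k'\|\,\|S_k\|_1\le CK^{17/9},\qquad
\|S_k'\|_2^2\le\|S_k\|\,\|S_k''\|_{\mathrm{TV}}\le CK^{35/18}.\qedhere
\]
\end{proof}

\paragraph{Proof of Proposition~\ref{prop:flat}.}
The second bound is \eqref{eq:thick}. For the first, apply Lemma~\ref{lem:individual} with $k_*$ equal to the index given by Lemma~\ref{lem:uniform}. \qed

\section{Limits in the grand canonical ensemble}\label{sec:limits}

We say that a random infinite sequence $\bL$ of continuous functions on $\T$ is \emph{balanced} if, for all measurable $\psi\ge0$,
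\begin{equation}\label{eq:balance}
\E\,\psi(L_1;L_2,L_3,\dots)=\E\int\psi(L;\bL)\,\one_{L>L_1}\,\mu(dL).
\end{equation}
Iterating $k$ times, we get
\[
\E\,\psi(L_1,\dots,L_k;L_{k+1},\dots)=\E\int\psi(\tilde L_1,\dots,\tilde L_k;\bL)\,\one_{\tilde L_1>\cdots>\tilde L_k>L_1}\,\mu^{\otimes k}(d\tilde L).
\]
So a balanced sequence is ordered, and it is a Gibbs ensemble by Lemma~\ref{lem:global}. Moreover the law of $L_{k+1}$ has density $Z_k$ with respect to that of $L_1$. Therefore, for bounded $\psi$,
\begin{equation}\label{eq:nextloop}
\E\,\psi(L_{k+2})=\E\bigl[R_k(L_{k+1})\,\psi(L_{k+1})\bigr].
\end{equation}

\begin{prop}\label{prop:compact}
Under the assumptions of Theorem~\ref{thm:univ}, for each $k$, the loops $L_1,\dots,L_k$ are present with probability tending to one and their laws are tight. Every subsequential limit of the stack is balanced.
\end{prop}

\begin{proof}
Write $L_k^*:=\sup L_k$. Taking $\psi=1$ in \eqref{eq:balanceN} and using (ii), we get
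\[
1\ge\Prob(L_1^*\le x)\,\mu_N(L>x+1)-o(1).
\]
By (i), $\mu_N(L>x+1)$ tends to $ce^{-\alpha x}$. Hence $\limsup_N\Prob(L_1^*\le x)\le Ce^{\alpha x}$.

Next, iterate \eqref{eq:balanceN} and bound the interactions by \eqref{eq:repulsive}. For $\psi\ge0$ this gives
\begin{equation}\label{eq:dom}
\E\bigl[\psi(L_1,\dots,L_k;L_{k+1},\dots)\one_{L_k^*>y}\bigr]
\le\E\int\psi(\tilde L;\bL)\,\one_{\tilde L_1>\cdots>\tilde L_k}\prod_{j=1}^k\one_{\sup\tilde L_j>y}\,\mu_N(d\tilde L_j).
\end{equation}
In particular
\[
\Prob(L_k^*>y,\ L_{k+1}^*\le x)\le\mu_N(\sup L>y)^k\,\Prob(L_1^*\le x).
\]
By induction on $k$, $\limsup_N\Prob(L_k^*\le x)\to0$ as $x\to-\infty$. On the event $\{L_k^*>y\}$, \eqref{eq:dom} dominates the law of the top $k$ loops by a weakly convergent sequence of finite measures. This proves tightness. It also shows that limiting loops are continuous and periodic.

It remains to pass to the limit in \eqref{eq:balanceN}. Take $\psi$ continuous with values in $[0,1]$, depending on finitely many loops, and vanishing when its first argument has supremum at most $a$. By \eqref{eq:repulsive} and (ii), the right-hand side of \eqref{eq:balanceN} lies between $I_N(\eps)-o(1)$ and $I_N(0)$, where
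\[
I_N(\eps):=\E\int\psi(L;\bL)\,\one_{L>L_1+\eps}\,\mu_N(dL).
\]
For continuous $f$, the set $\{\min(L-f)=\eps\}$ is $\mu$-negligible. Skorokhod's representation theorem, (i) and bounded convergence then show that $I_N(\eps)$ converges along the subsequence to the same expression for the limit, for every $\eps\ge0$. Letting $\eps\to0$ gives \eqref{eq:balance} for our $\psi$. The general case follows by a monotone class argument.
\end{proof}

\begin{prop}\label{prop:free}
The ensemble $\A$ has a continuous version, which is balanced.
\end{prop}

\begin{proof}
Let $\mu_N$ be the restriction of $\mu$ to $\{L>-N\}$, and let $w_N(L\mid\bL)=\one_{L>L_1}$. The corresponding grand canonical ensemble satisfies (i) and (ii). By the Karlin--McGregor formula, its loops are the world lines of free fermions at inverse temperature $\alpha$ and zero chemical potential. The one-particle Hamiltonian is $-\partial_x^2+x$ on $(-N,\infty)$ with a Dirichlet condition. Its normalized eigenfunctions are $\Ai(x+v_j)/\Ai'(-a_j)$, with eigenvalues $-v_j$, where $v_j:=N-a_j$.

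By the finite-temperature Wick lemma, applied as in \cite{LMS} or \cite[Section~6 and Lemma~B.1]{BB}, these loops form a determinantal process. Its kernel is \eqref{eq:kernel} with $dv$ replaced by
\[
\sum_{j\ge1}\Ai'(-a_j)^{-2}\,\delta_{v_j}.
\]
The classical asymptotics $\Ai'(-a_j)^{-2}\sim\pi a_j^{-1/2}\sim a_{j+1}-a_j$ show that these measures converge vaguely to Lebesgue measure, with uniformly bounded mass on unit intervals. The integrands in \eqref{eq:kernel} decay at least exponentially as $v\to\pm\infty$. So, for fixed times, the kernels converge to $M_\alpha$ locally uniformly.

Take a subsequential limit of the stacks. It is balanced by Proposition~\ref{prop:compact}. By \eqref{eq:dom}, $\Prob(L_k^*>y)\le\mu(\max L>y)^k/k!$. Hence the number of loops reaching above $y$ has all moments bounded uniformly in $N$, and the correlation measures pass to the limit. The limit is thus determinantal with kernel $M_\alpha$.
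\end{proof}

\section{Classification of Gibbs ensembles}\label{sec:unique}

For a Gibbs ensemble $\bL$, set
\[
\eps_k:=\E\bigl[\|\eta_{k+1}\|+\|\eta_{k+2}\|+h_{k+1}-h_{k+2}\bigr],\qquad \zeta_k:=h_{k+1}-\gamma_k .
\]
Condition on $L_{12K+1}$ and apply Lemma~\ref{lem:global} and Proposition~\ref{prop:flat}. The average of $\eps_k$ over $2K\le k\le3K$ is then at most $CK^{-1/36}$. Call a sequence of integers $k\to\infty$ \emph{good} for $\bL$ if $\eps_k\to0$ along it. By averaging, any two Gibbs ensembles have a common good sequence. By \eqref{eq:sandwich}, for every test function $\phi$ and large $k$,
\begin{equation}\label{eq:cond}
\E\,\Bigl|\E\bigl[\phi(\bL-\zeta_k)\mid L_{k+1}\bigr]-\E_k^0\phi(\bL+\gamma_k)\Bigr|\le C_\phi\,\eps_k .
\end{equation}

\begin{lem}\label{lem:noshift}
If $\bL$ is balanced, then along any good sequence $\zeta_k\to0$ in probability, and
\begin{equation}\label{eq:identify}
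\E_k^0\phi(\bL+\gamma_k)\to\E\phi(\bL)
\end{equation}
for every test function $\phi$.
\end{lem}

\begin{proof}
Let $Y:=-\alpha^{-1}\ln R_k(L_{k+1})$ and $Y':=-\alpha^{-1}\ln R_k(L_{k+2})$. By \eqref{eq:Rk}, both $\E|Y-\zeta_k|$ and $\E|Y-Y'|$ are at most $\eps_k$. Let $\chi(y):=\max(-1,\min(y,1))$. By \eqref{eq:nextloop}, $\E\chi(Y')=\E[e^{-\alpha Y}\chi(Y)]$. Hence
\[
c\,\E\min(Y^2,1)\le\E\bigl[(1-e^{-\alpha Y})\chi(Y)\bigr]=\E\chi(Y)-\E\chi(Y')\le\eps_k .
\]
So $\zeta_k\to0$ in probability, and \eqref{eq:identify} follows from \eqref{eq:cond}.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:univ}.}
The left-hand side of \eqref{eq:identify} does not depend on the ensemble. Using a common good sequence, we see that any two balanced ensembles have the same law. By Proposition~\ref{prop:free}, this is the law of $\A$. Proposition~\ref{prop:compact} concludes the proof. \qed

\paragraph{Proof of Theorem~\ref{thm:class}.}
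Being balanced, $\A$ is a Gibbs ensemble. So are its translates and their mixtures.

Conversely, let $\bL$ be a Gibbs ensemble, and take a sequence that is good for both $\bL$ and $\A$. Apply \eqref{eq:cond} to $\bL$ and \eqref{eq:identify} to $\A$. For every test function $\phi$ we obtain
\[
\E\bigl[\phi(\bL-\zeta_k)\mid L_{k+1}\bigr]\to\E\phi(\A)\quad\text{in }L^1 .
\]
In particular $L_1(0)-\zeta_k$ is tight, hence so is $\zeta_k$. Pass to a subsequence along which $\zeta_k$ converges in law to some $\zeta$. Since $\zeta_k$ is a function of $L_{k+1}$, the pair $(\bL-\zeta_k,\zeta_k)$ converges in finite-dimensional distributions to an independent pair $(\A,\zeta)$. The sum of its two components is $\bL$ for every $k$. Therefore $\bL$ has the law of $\A+\zeta$. \qed

\paragraph{Proof of Corollary~\ref{cor:kpz}.}
Let $d_j:=\min(\A_j-\A_{j+1})$. By Lemmas~\ref{lem:gaps} and~\ref{lem:global}, the $\alpha d_j$ are independent and exponential with rates $j$. Their variances are summable, so $\alpha\sum_{j\le k}d_j-\ln k$ converges almost surely to some $\Gamma$. The $k$-th partial sum has the law of the maximum of $k$ independent standard exponential variables. Hence $\Gamma$ is a standard Gumbel variable, and the limit in the corollary is $\mathcal H:=\alpha\A_1(0)-\Gamma$.

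The variable $\A_1(0)-\sum_{j\le k}d_j$ is a function of $\A_{k+1}$ and of the first $k$ shapes. It is thus independent of $(d_1,\dots,d_k)$. In the limit, $\mathcal H$ is independent of the whole sequence $(d_j)$, hence of $\Gamma$. Therefore
\[
F_\alpha(s)=\Prob(\Gamma\le\alpha s-\mathcal H)=\E\exp\bigl(-e^{-\alpha s}e^{\mathcal H}\bigr).
\]
We conclude by \eqref{eq:acq} and the uniqueness of Laplace transforms. \qed

\section{Edge behavior of three interacting models}\label{sec:models}

We prove Theorem~\ref{thm:models} by writing each model as a loop gas. In each case, assumption (i) of Theorem~\ref{thm:univ} comes from Lemma~\ref{lem:walks}.

\paragraph{Fermions in a trap.}
In the basis of ordered particle configurations, nearest-neighbor hopping produces no signs. By the Feynman--Kac formula, the $X_j$ are the positions at time $0$ of a grand canonical ensemble of ordered closed walks of duration $\alpha\ell^2$. Each walk jumps at rate $1$ in each direction and carries the weight $\exp(-\int V(X/N))$. Each pair carries the weight $\exp(-\int U(X_i-X_j))$, $i<j$.

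Set $L(t):=(X(\ell^2t)-Nx_0)/\ell$. The potential becomes $V_N(y)=\ell^2V(x_0+\ell y/N)$, which tends to $y$ locally uniformly. The assumptions on $V$ give constants $0<c<C$ with $V_N(y)\ge\min(cy,Cy)$ for all $y$ and $N$. So (i) holds.

The interaction is $\one_{L>L_1}$ times the pair weights involving the new loop. It satisfies \eqref{eq:repulsive} because $U\ge0$. Each site holds at most one particle, so for $L>L_1+\eps$ we have
\[
1-w_N(L\mid\bL)\le\alpha\ell^2\sum_{d>\eps\ell}U(d)\to0 .
\]
This proves (ii).

\paragraph{Shift-mixing.}
For the other two models we use Borodin's shift-mixing~\cite{Bor}, which Betea and Bouttier~\cite{BB} identified with the passage to the grand canonical ensemble. To a partition $\lambda$ and a charge $e\in\Z$, associate the positions $X_j:=\lambda_j-j+\frac12+e$ and the energy $|\lambda|+e^2/2$. Deleting $X_1$ gives the configuration of the partition $(\lambda_2,\lambda_3,\dots)$ with charge $e-1$, and it lowers the energy by exactly $X_1$.

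In both models, take $e$ constant in time and independent of $\lambda(\cdot)$, with probability proportional to $\exp(-\alpha e^2/(2\ell))$. Since $\alpha/\ell$ equals $-N\ln u$ in model (b) and $\beta$ in model (c), this amounts to replacing $|\lambda|$ by the energy in the weight. Deleting the top path is a bijection from configurations to pairs made of a configuration and a closed path above it. If the weight factorizes under this bijection, the stack of paths $X_j(\cdot)$ satisfies \eqref{eq:balanceN}.

The charge is of order $\ell^{1/2}$. So it suffices to prove the convergence for $X_j$ in place of $\lambda_j$.

\paragraph{Cylindric crystals.}
The total weight is finite because $p\le p(0)$. Let $b:=\ln p(0)/\ln u$. The factor contributed by the top path $X$ is
\[
\prod_{i\in\Z/N\Z}p\bigl(X(i+1)-X(i)\bigr)\,u^{X(i)-b}.
\]
With $L(t):=(X(\lfloor Nt/\alpha\rfloor)-b)/\ell$, this is the weight of a closed walk times $e^{-\int L}$. The rescaled free walk has variance $\sigma^2N/\ell^2=2\alpha$ at time $\alpha$, so (i) holds. The interaction is $\one_{L>L_1}$, so (ii) is trivial.

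\paragraph{The $q$-deformed cylindric Plancherel process.}
For $q=0$ the total weight is $e^{\beta\vartheta^2}\prod_{k\ge1}(1-e^{-\beta k})^{-1}$, by \cite[Proposition~6.1 and Remark~6.2]{BB}. For general $q$ it lies between $1$ and this value. If $J$ is the total number of jumps, replacing $\vartheta$ by $2\vartheta$ therefore gives
\[
\E\,2^J\le e^{4\beta\vartheta^2}\prod_{k\ge1}(1-e^{-\beta k})^{-1}=e^{O(\vartheta^{5/3})}.
\]
So $J\le\vartheta^2$ with probability tending to one.

Apart from the factors $1-q^d$, the top path contributes $\vartheta$ per jump, times $\exp(-\int_0^\beta X)$. This is the weight of a closed walk jumping at rate $\vartheta$ in each direction, times $\exp(-\int_0^\beta(X-2\vartheta))$. With $L(t):=(X(t/\ell)-2\vartheta)/\ell$, the last factor is $e^{-\int L}$, and the free walk has variance $2\vartheta\beta/\ell^2=2\alpha$ at time $\alpha$. So (i) holds.

The interaction is $\one_{L>L_1}$ times the factors $1-q^d$ coming from the difference of the top two rows. It satisfies \eqref{eq:repulsive}. If $L>L_1+\eps$ and both loops have at most $\vartheta^2$ jumps, then
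\[
1-w_N(L\mid\bL)\le2\vartheta^2q^{\eps\ell-1}\to0 .
\]
The free walk makes a Poisson number of jumps with mean $2\alpha\ell^2$, and it is closed with probability of order $1/\ell$. By the last assertion of Lemma~\ref{lem:walks}, the loops $L$ with more than $\vartheta^2$ jumps contribute $o(1)$ to the integral in (ii). This proves (ii) and completes the proof of Theorem~\ref{thm:models}. \qed

\section{Conclusion}\label{sec:concl}

Convexity and monotonicity were used only for Brownian loops. The microscopic models enter only through the equation \eqref{eq:balanceN}, which also fixes the location of the edge. This is why no exact solution of these models is needed.

Three questions remain open. The first is to allow attraction between the loops, as long as it creates no bound state. The second is to treat trapped interacting fermions at fixed particle number, for which shift-mixing is not available. The third is to obtain estimates that are uniform as $\alpha\to\infty$, which would connect our results with Tracy--Widom universality at zero temperature. We also note that the exponent $1/36$ in Proposition~\ref{prop:flat} is not expected to be sharp.

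\appendix
\section{Basics of closed random walks}\label{sec:walks}

Consider either the walk with step law $p$ of model (b), or the continuous-time simple symmetric walk. Rescale space by $\ell\to\infty$, and rescale time so that the variance at time $\alpha$ is $2\alpha$. Let $\Lambda_N$ be the sum, over all starting points in some translate of $\ell^{-1}\Z$, of the law of the rescaled walk restricted to the paths with $L(\alpha)=L(0)$.

\begin{lem}\label{lem:walks}
Assume that $V_N(y)\to y$ locally uniformly, and that $V_N(y)\ge\underline V(y):=\min(cy,Cy)$ for some constants $0<c<C$. Then $\mu_N:=e^{-\int V_N(L)}\Lambda_N$ satisfies assumption (i) of Theorem~\ref{thm:univ}. If $B_N$ is a set of loops, invariant under vertical translations, whose probability under the bridge law tends to $0$, then $\mu_N(B_N\cap\{\sup L>a\})\to0$.
\end{lem}

\begin{proof}
By the local limit theorem, the walk is closed with probability $(1+o(1))\,\ell^{-1}(4\pi\alpha)^{-1/2}$. Conditioned on this event, it converges to the Brownian bridge~\cite{Lig}. Hence $\mu_N\to\mu$ weakly on each set $\{\|L\|<R\}$.

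It remains to control the tails. Let $\osc L:=\sup L-\inf L$. By the local limit theorem again, each half of the bridge has a bounded density with respect to the free walk. Doob's inequality then shows that every exponential moment of $\osc L$ under the bridge law remains bounded as $\ell\to\infty$. Moreover
\[
\int V_N(L)\ge\alpha\underline V(\sup L)-\alpha C\osc L .
\]
Summing over the vertical translates of a given bridge, we get for every translation-invariant set $B$ and every $x\in\R$
\[
\mu_N\bigl(B\cap\{\sup L>x\}\bigr)\le C'\,\E_{\mathrm{bridge}}\bigl[\one_B\,e^{\alpha C\osc L}\bigr]\int_{x-1}^\infty e^{-\alpha\underline V(y)}\,dy .
\]
So, within $\{\sup L>a\}$, the loops with a large supremum or a large oscillation have uniformly small mass. This proves (i). The last assertion follows from the same bound and the Cauchy--Schwarz inequality.
\end{proof}

\begin{thebibliography}{DLMS16}
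\bibitem[ACH24]{ACH} A. Aggarwal, I. Corwin and M. Hegde. Scaling limit of the colored ASEP and stochastic six-vertex models. arXiv:2403.01341.
\bibitem[ACQ11]{ACQ} G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64, 2011.
\bibitem[AH23]{AH} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.
\bibitem[BB19]{BB} D. Betea and J. Bouttier. The periodic Schur process and free fermions at finite temperature. \emph{Math. Phys. Anal. Geom.} 22, 2019. arXiv:1807.09022.
\bibitem[BG16]{BG} A. Borodin and V. Gorin. Moments match between the KPZ equation and the Airy point process. \emph{SIGMA} 12, 2016.
\bibitem[Bor74]{Borell} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12, 1974.
\bibitem[Bor07]{Bor} A. Borodin. Periodic Schur process and cylindric partitions. \emph{Duke Math. J.} 140, 2007.
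\bibitem[CH14]{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195, 2014.
\bibitem[DLMS16]{DLMS} D. S. Dean, P. Le Doussal, S. N. Majumdar and G. Schehr. Noninteracting fermions at finite temperature in a $d$-dimensional trap: universal correlations. \emph{Phys. Rev. A} 94, 2016.
\bibitem[DS25]{DS} E. Dimitrov and C. Serio. Uniform convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 61, 2025.
\bibitem[DSYZ26]{DSYZ} E. Dimitrov, S. Sarieddine, Z. Yang and Z. Zhou. The periodic Airy line ensembles. arXiv:2610.16611.
\bibitem[FS97]{FuS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.
\bibitem[FS23]{FeS} P. L. Ferrari and S. Shlosman. The Airy$_2$ process and the 3D Ising model. \emph{J. Phys. A} 56, 2023.
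\bibitem[Har04]{Har} G. Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130, 2004.
\bibitem[HW23]{HW} J. He and M. Wheeler. Periodic $q$-Whittaker and Hall--Littlewood processes. arXiv:2310.03527.
\bibitem[IMS23]{IMS} T. Imamura, M. Mucciconi and T. Sasamoto. Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials. \emph{Forum Math. Pi} 11, 2023.
\bibitem[Joh07]{Joh} K. Johansson. From Gumbel to Tracy--Widom. \emph{Probab. Theory Related Fields} 138, 2007.
\bibitem[Kos21]{Kos} S. Koshida. Free field theory and observables of periodic Macdonald processes. \emph{J. Combin. Theory Ser. A} 182, 2021.
\bibitem[KR80]{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions. \emph{J. Multivariate Anal.} 10, 1980.
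\bibitem[Lia26]{Liao} Y. Liao. The Airy line ensemble at the edge of uniform alternating sign matrices. arXiv:2609.20603.
\bibitem[Lig68]{Lig} T. M. Liggett. An invariance principle for conditioned sums of independent random variables. \emph{J. Math. Mech.} 18, 1968.
\bibitem[LMS17]{LMS} P. Le Doussal, S. N. Majumdar and G. Schehr. Periodic Airy process and equilibrium dynamics of edge fermions in a trap. \emph{Ann. Physics} 383, 2017.
\bibitem[LW20]{LW} K. Liechty and D. Wang. Asymptotics of free fermions in a quadratic well at finite temperature and the Moshe--Neuberger--Shapiro random matrix model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.
\bibitem[NZ79]{NZ} X. X. Nguyen and H. Zessin. Integral and differential characterizations of the Gibbs process. \emph{Math. Nachr.} 88, 1979.
\bibitem[Pr\'e73]{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
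\bibitem[St\'e19]{Ste} J.-M. St\'ephan. Free fermions at the edge of interacting systems. \emph{SciPost Phys.} 6, 2019.
\end{thebibliography}

\end{document}
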